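\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\G}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{Random matrix spectra and eigenstate entanglement\\ of nearest-neighbour spin chain Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are time-independent nearest-neighbour Hamiltonians, on a ring of $n$ spins of fixed dimension, whose energy levels have the local statistics of the Gaussian orthogonal ensemble as $n\to\infty$. The result concerns the whole many-body spectrum at the scale of individual levels, and it holds for a typical single choice of the $O(n)$ random couplings. The same Hamiltonians have a Gaussian density of states. Almost all of their eigenstates are entangled across every bipartition to within one bit per site of the maximum, up to a logarithmic term. The Hamiltonians are built from a two-layer qubit circuit, which is shown to have the same level statistics and entanglement within a logarithm of the maximum. The models are special, since the circuit is an exponentially weak random perturbation of a Clifford circuit. The corresponding conjecture for generic chains remains open.
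\end{abstract}

\section{Introduction}
The usual test of whether a quantum spin chain is chaotic is to compare the spacings between its energy levels with those of a large Gaussian random matrix. The test goes back to the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, and it is usually applied to ratios of consecutive spacings \cite{OH}. The eigenstates of a chaotic chain are also expected to be almost as entangled as random states \cite{Page}.

Keating, Linden and Wells \cite{KLW} proved the coarse forms of these expectations. Nearest-neighbour chains have a Gaussian density of states, and most eigenstates of a translationally invariant chain of $n$ qubits are nearly maximally entangled on blocks of order $\log n$ qubits. In a companion paper \cite{KLW2} they found random matrix spacings numerically. The obstacle to a proof is that a chain has exponentially many levels but only $O(n)$ couplings, whereas universality theorems such as \cite{LSY} need a Gaussian component in every matrix element.

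Most exact results for local systems concern the spectral form factor. It has been computed for periodically driven chains at fixed time, as the local dimension \cite{CDC} or the length \cite{BKP} tends to infinity. Ippoliti \cite{Ipp} recently proved a ramp in the form factor of a static local Hamiltonian. Such results do not give the distribution of neighbouring levels. Pozsgay \cite{Poz} found Wigner--Dyson correlations in selected sectors of an integrable chain. On the side of eigenstates, Ippoliti and Long \cite{IL} showed that circuits made from linear feedback shift registers have thermal, volume-law eigenstates (see also \cite{Tsuji}), and embedded these circuits in static Hamiltonians. The eigenphases of their circuits are equally spaced. We know of no earlier proof of random matrix local statistics for the full spectrum of a static, geometrically local many-body Hamiltonian.

This paper gives such a proof for one family of Hamiltonians. Weak random rotations are added to a shift register circuit. In the eigenbasis of the shift register, the matrix elements of these rotations are character sums over a finite field. The theorems of Weil, Deligne and Katz show that on almost every short window of levels they form a full Gaussian matrix, although there are only $O(n)$ random numbers in the model. A separate argument removes the exponentially many levels outside the window. The circuit is then coupled to a tilted chain of clock spins. This chain has disjoint many-body bands, each of which carries a smooth image of the spectrum of the circuit.

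Several ideas are borrowed. The unperturbed circuit, the bound (\ref{eth}) and the change of basis in Section \ref{proof1} are due to \cite{IL}; clocks with many hands appear earlier in \cite{BT}. Shift registers are close relatives of quantum cat maps, whose matrix elements were studied in \cite{KR} and whose perturbations show random matrix statistics numerically \cite{KM}. The weak coupling regime is that of Rosenzweig and Porter \cite{RP}, used rigorously for Schr\"odinger operators in \cite{VV}. The change of variables in Lemma \ref{reduce} is modelled on the treatment of white noise potentials in \cite{AC}.

Section \ref{model} defines the models and Section \ref{results} states the results. Section \ref{proof1} deduces the theorem for Hamiltonians from the theorem for circuits, which is proved in Section \ref{proof2}. Section \ref{dis} describes what is left open. The character sums are evaluated in Appendix \ref{sums}.

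\section{Spin chain circuits and Hamiltonians}\label{model}
The circuit acts on a line of $L$ qubits, with Pauli matrices $\sigma_j^{(1)},\sigma_j^{(2)},\sigma_j^{(3)}$. Put $Q=2^L$ and $P=Q-1$. Let
\begin{equation}
 f(z)=z^L+f_1z^{L-1}+\dots+f_{L-1}z+1
\end{equation}
be a primitive polynomial over $\F_2$, so that its roots have multiplicative order $P$. Let $\mathcal N$ be the set of odd $j<L$ with $f_j=1$, and assume that $N=|\mathcal N|\ge L/5$. Almost all primitive polynomials satisfy this. Indeed, the proportion of polynomials that are primitive is at least a constant times $1/(L\log L)$, while the proportion with $N<L/5$ is exponentially small.

On the qubits $j$ and $j+1$ define the Clifford gate
\begin{equation}
 u_j^0|x,y\ra=|f_jx+y,\,x\ra,\qquad x,y\in\F_2 .
\end{equation}
Let $\alpha_j$, for $j\in\mathcal N$, be independent standard normal variables. For a parameter $K=K(L)$ put
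\begin{equation}
 u_j=u_j^0\exp\Big(i\epsilon\,\alpha_j\sigma_j^{(2)}\sigma_{j+1}^{(3)}\Big),\qquad
 \epsilon=\frac{2\pi K}{P}\sqrt{\frac QN},
\end{equation}
and put $u_j=u_j^0$ for $j\notin\mathcal N$. The circuit is
\begin{equation}
 U=\prod_{j\text{ even}}u_j\prod_{j\text{ odd}}u_j ,
\end{equation}
and $U^0$ denotes the same product of the gates $u_j^0$. The matrix $U$ is real, so its eigenphases occur in pairs $\pm\theta$. It will be seen that $K$ is the typical size of a matrix element of the perturbation, in units of the level spacing.

For the Hamiltonian, fix $r\ge1$ and take $L=rn$. Each of the $n$ sites of a ring carries $r$ consecutive qubits of the circuit and one further qubit, called the clock. The local dimension is $2^{r+1}$. With $u_L=1$, let
\begin{equation}
 v_j=u_{(j-1)r+1}\cdots u_{jr},\qquad j=1,\dots,n .
\end{equation}
Then $v_j$ acts on the sites $j$ and $j+1$, and $v_n$ acts on the site $n$ alone. Let $\tau_j^\pm$ be the raising and lowering operators of the clock at site $j$, labelled cyclically. Define
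\begin{equation}\label{H}
 H_n=\sum_{j=1}^nb_j\,\tau_j^+\tau_j^-+J\sum_{j=1}^n\Big(\tau_j^+\tau_{j+1}^-\,v_j+\tau_j^-\tau_{j+1}^+\,v_j^\dagger\Big),\qquad J=\frac1{20},
\end{equation}
where the $b_j$ are uniform on $[j-\frac1{10},j+\frac1{10}]$, independent of each other and of the $\alpha_j$. After subtracting a constant and dividing by $n^{3/2}$, this is a nearest-neighbour Hamiltonian with the normalisation of \cite{KLW}.

\section{Results}\label{results}
Let $\mathrm{Sine}_1$ be the point process of unit density that describes the bulk of the Gaussian orthogonal ensemble (GOE). Let $\mu_k$ be the joint law of $k$ consecutive spacings, starting from a typical point of this process. Thus $\mu_1$ is the Gaudin--Mehta distribution. For a pure state, $S_A$ denotes the von Neumann entropy, in bits, of its reduction to a set $A$.

Both theorems assume that
\begin{equation}\label{K}
 K\to\infty,\qquad K\le L^{1/20000}.
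\end{equation}
No attempt has been made to optimise the exponent. All limits are in probability with respect to the random couplings.

\begin{theorem}[Level statistics and entanglement of a nearest-neighbour Hamiltonian]\label{main}
Fix $r\ge1$ and assume (\ref{K}). As $n\to\infty$ the Hamiltonian $H_n$ has the following properties.
\begin{enumerate}
\item[(i)] Its density of states, centred and scaled, tends weakly to the standard normal distribution.
\item[(ii)] All but a vanishing proportion of its eigenvalues have multiplicity exactly two. Let $E_1<E_2<\cdots$ be all of its distinct eigenvalues and let $d_i=E_{i+1}-E_i$. For every $k$, the empirical distribution of
\begin{equation}
 \big(d_{i+1}/d_i,\ \dots,\ d_{i+k}/d_i\big)
\end{equation}
tends weakly to the law of $(s_1/s_0,\dots,s_k/s_0)$, where $(s_0,\dots,s_k)$ has the GOE law $\mu_{k+1}$.
\item[(iii)] In every orthonormal eigenbasis, all but a vanishing proportion of the eigenstates satisfy
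\begin{equation}
 S_A\ge r\min\big(|A|,\,n-|A|\big)-8\log_2L
\end{equation}
simultaneously for all sets $A$ of sites.
\end{enumerate}
\end{theorem}

The largest possible value of $S_A$ is $(r+1)\min(|A|,n-|A|)$. The doubling in (ii) comes from the pairs $\pm\theta$. As with the Kramers degeneracy discussed in \cite{KLW,KLW2}, each pair is counted once. Since the statements hold for a typical realisation, a diagonal argument gives:

\begin{corollary}[Non-random Hamiltonians]
For every $r\ge 1$ there is a fixed sequence of nearest-neighbour Hamiltonians, on rings of $n$ spins of dimension $2^{r+1}$, with the properties (i), (ii) and (iii).
\end{corollary}

Theorem \ref{main} rests on the following result, which concerns qubits only.

\begin{theorem}[Level statistics and entanglement of a two-layer qubit circuit]\label{circuit}
Assume (\ref{K}), and let $\theta_1\le\dots\le\theta_Q$ be the eigenphases of $U$. As $L\to\infty$:
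\begin{enumerate}
\item[(i)] For every $k$ and every fixed arc of the circle, the empirical distribution of
\begin{equation}
 \frac{Q}{2\pi}\big(\theta_{i+1}-\theta_i,\ \dots,\ \theta_{i+k}-\theta_{i+k-1}\big),
\end{equation}
over the $\theta_i$ in the arc, tends weakly to $\mu_k$.
\item[(ii)] For all but a vanishing proportion of the $i$, every unit vector $\varphi$ in the span of the eigenvectors with eigenphases $\pm\theta_i$ satisfies
\begin{equation}
 S_A(\mathcal U\varphi)\ge\min\big(|A|,\,L-|A|\big)-7\log_2L
\end{equation}
for all sets $A$ of qubits and all Clifford unitaries $\mathcal U$.
\end{enumerate}
\end{theorem}

Below, ``with high probability'' means with probability tending to one, and $C$ denotes a constant independent of the size of the system. The operator norm is $\|\cdot\|$, and $\|\cdot\|_p$ is the Schatten norm with the unnormalised trace. It is assumed throughout that $|\alpha_j|\le L$ for all $j$ whenever a statement is made with high probability.

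\section{Proof of Theorem \ref{main}}\label{proof1}
\begin{proof}
The hopping term in (\ref{H}) has norm $O(n)$. The field term is a sum of independent two-valued variables with standard deviation of order $n^{3/2}$. Part (i) therefore follows from Lyapunov's central limit theorem. For the other parts, $H_n$ will be reduced to free fermions and its bands will be analysed.

Let $\widehat U=v_1\cdots v_n=u_1\cdots u_{L-1}$. Moving the rightmost gate of a product to its left end conjugates the product by that gate. At most $L^2$ such moves, with exchanges of commuting gates, turn $U$ into $\widehat U$. Hence $\widehat U=\Gamma_*U\Gamma_*^{-1}$, where $\Gamma_*$ is a product of at most $L^2$ gates.

Regard a raised clock as a particle, and put $C_j=v_jv_{j+1}\cdots v_n$. For the configuration $s$ with particles at $j_1<\dots<j_p$ let
\begin{equation}
 \Gamma_s=C_{j_p}\cdots C_{j_1},\qquad \Gamma=\sum_s|s\ra\la s|\otimes\Gamma_s .
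\end{equation}
Suppose that $s'$ arises from $s$ by a hop from $j+1$ to $j$, with $j<n$. Then $\Gamma_{s'}=v_j\Gamma_s$, because $v_j$ commutes with $C_{j'}$ for $j'\ge j+2$. For a hop from $1$ to $n$ one finds instead $v_n\Gamma_s=\Gamma_{s'}\widehat U$. So $\Gamma^\dagger H_n\Gamma$ is given by (\ref{H}) with $v_1,\dots,v_{n-1}$ replaced by $1$ and $v_n$ replaced by $\widehat U$.

On the eigenspace of $\widehat U$ with eigenphase $\theta$, this is an $XX$ ring with a twisted boundary condition. By the Jordan--Wigner transform its $p$-particle levels are sums of $p$ distinct eigenvalues of an $n\times n$ periodic Jacobi matrix. That matrix has diagonal $b_j$, hopping $J$ and characteristic polynomial
\begin{equation}
 \Delta(\varepsilon)-2J^ny,\qquad y=(-1)^{p-1}\cos\theta,
\end{equation}
where $\Delta$ does not depend on $y$. Call the roots $\varepsilon_1(y)<\dots<\varepsilon_n(y)$. The spectrum of $H_n$ consists of the numbers
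\begin{equation}\label{levels}
 E_I\big((-1)^{|I|-1}\cos\theta_i\big),\qquad E_I(y)=\sum_{k\in I}\varepsilon_k(y),
\end{equation}
for $I\subset\{1,\dots,n\}$ and $1\le i\le Q$. The range of $E_I$ on $[-1,1]$ will be called the band $I$.

The hopping matrix has norm at most $1/10$, so $|\varepsilon_k-k|\le1/5$. Differentiating the characteristic equation gives
\begin{equation}
 \varepsilon_k'=\frac{2J^n}{\prod_{l\ne k}(\varepsilon_k-\varepsilon_l)},\qquad
 \frac{\varepsilon_k''}{\varepsilon_k'}=-\sum_{l\ne k}\frac{\varepsilon_k'-\varepsilon_l'}{\varepsilon_k-\varepsilon_l}.
\end{equation}
It follows that, uniformly in $k$ and $y$,
\begin{equation}\label{widths}
 \frac{C^{-n}}{n!}\le|\varepsilon_k'|\le\frac{C^n}{n!},\qquad |\varepsilon_k''|\le\frac{C^n}{(n!)^2}.
\end{equation}
By the Littlewood--Offord inequality of Erd\H os \cite{Erdos}, all but a proportion $O(n^{-1/2})$ of the sets $I$ satisfy $|E_I'(0)|\ge\frac12\min_k|\varepsilon_k'(0)|$. Call these sets good. For a good set, (\ref{widths}) shows that
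\begin{equation}\label{affine}
 E_I'(y)=\big(1+o(1)\big)E_I'(0)\qquad\text{uniformly on }[-1,1].
\end{equation}

Next, the bands are disjoint with high probability. Let $\psi_l$ be the unit eigenvector belonging to $\varepsilon_l(0)$. For $j\ne l$ we have $|b_j-\varepsilon_l|\ge7/10$, so the eigenvalue equation gives $|\psi_l(l)|^2\ge48/49$. Also
\begin{equation}
 \frac{\partial\varepsilon_l(0)}{\partial b_k}=|\psi_l(k)|^2,\qquad\sum_l|\psi_l(k)|^2=1 .
\end{equation}
If $k$ belongs to exactly one of $I$ and $I'$, then $E_I(0)-E_{I'}(0)$ therefore has derivative at least $1/2$ in modulus with respect to $b_k$. This difference is less than $5^{-n}$ in modulus with probability $O(5^{-n})$. There are only $4^n$ pairs of sets, and by (\ref{widths}) each band has width $o(5^{-n})$, which proves the claim.

Each band contains $Q$ levels, so the bands that are not good may be ignored. In a good band the distinct levels correspond monotonically to the distinct eigenphases in $[0,\pi]$. Since $\mu_1$ has no atom at zero, Theorem \ref{circuit}(i) shows that almost all eigenphases are simple. Almost all levels are therefore exactly double. On any compact subinterval of $(0,\pi)$, equations (\ref{levels}) and (\ref{affine}) show that a ratio of nearby level spacings is $1+o(1)$ times the corresponding ratio of eigenphase spacings. The order of the levels may be reversed, but $\mu_{k+1}$ is invariant under reversal. Part (ii) now follows from Theorem \ref{circuit}(i).

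Finally, let $\Psi$ be any unit eigenvector whose eigenvalue lies in a good band and corresponds to $\pm\theta_i$. It has the form
\begin{equation}
 \Psi=\sum_s\sqrt{p_s}\,|s\ra\otimes\Gamma_s\Gamma_*\varphi_s,
\end{equation}
where the $p_s$ are probabilities and the $\varphi_s$ are unit vectors in the span of the eigenvectors of $U$ with eigenphases $\pm\theta_i$. Measure first the clocks outside $A$ and then those inside $A$. Concavity of the entropy, applied at each step, gives
\begin{equation}
 S_A(\Psi)\ge\sum_sp_s\,S_A(\Gamma_s\Gamma_*\varphi_s).
\end{equation}
The operator $\Gamma_s\Gamma_*$ is a product of at most $2L^2$ gates, so it is within $2L^3\epsilon=o(1/L)$ of a Clifford unitary. By Fannes' inequality, replacing it by that unitary changes the entropy by $O(1)$. Part (iii) follows from Theorem \ref{circuit}(ii).
\end{proof}

\section{Proof of Theorem \ref{circuit}}\label{proof2}
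The proof has three parts. The matrix elements of the perturbation are first described in the eigenbasis of $U^0$. The levels outside a short window are then removed. Lastly the matrix that remains is compared with a deformed GOE matrix.

\subsection{The unperturbed circuit}
The gate $u_j^0$ acts on the labels $x\in\F_2^L$ of the basis states by a symmetric matrix $\mm_j$. The product $\mm_1\cdots\mm_{L-1}$ is the companion matrix of $f$ \cite{Fiedler}. As in Section \ref{proof1}, it is conjugate to $\mm=\mm_{\rm e}\mm_{\rm o}$, where $\mm_{\rm e}$ and $\mm_{\rm o}$ are the products over even and odd $j$. Since $f$ is primitive, $\F=\F_2[\mm]$ is the field with $Q$ elements and $\mm$ generates $\F^\times$. The space $\F_2^L$ is one-dimensional over $\F$, and will be identified with it.

The form $\beta(x,y)=x^T\mm_{\rm o}y$ is symmetric and non-degenerate, and $\beta(\mm x,y)=\beta(x,\mm y)$. Hence $\beta(x,y)=\tr(\kappa xy)$ for some $\kappa\ne0$, where $\tr$ is the trace from $\F$ to $\F_2$. Every element of $\F$ is a square, so the identification may be chosen with $\kappa=1$. Put $e(x)=(-1)^{\tr x}$, which satisfies $e(x^2)=e(x)$, and define
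\begin{equation}
 X_a|x\ra=|x+a\ra,\qquad Z_b|x\ra=e(bx)|x\ra,\qquad U_s|x\ra=|sx\ra .
\end{equation}
Up to phases, the operators $X_aZ_b$ are the tensor products of Pauli matrices. If $a$ is the $j$th coordinate vector and $j\in\mathcal N$, then $e(a^2)=-1$ and
\begin{equation}
 Y_a:=iX_aZ_a=\sigma_j^{(2)}\sigma_{j+1}^{(3)} .
\end{equation}
From now on $\mathcal N$ is regarded as this set of elements $a\in\F^\times$. The odd gates act on disjoint pairs of qubits, so
\begin{equation}
 U=U^0e^{2\pi iV/P},\qquad U^0=U_{\mm},\qquad V=K\sqrt{\frac QN}\sum_{a\in\mathcal N}\alpha_aY_a .
\end{equation}

For a character $\chi$ of $\F^\times$, the operator
\begin{equation}\label{proj}
 \Pi_\chi=\frac1P\sum_{s\ne0}\bar\chi(s)U_s
\end{equation}
projects onto the eigenspace of $U^0$ with eigenvalue $\chi(\mm)$. Its range is spanned by $\phi_\chi=P^{-1/2}\sum_{x\ne0}\bar\chi(x)|x\ra$, together with $|0\ra$ if $\chi$ is trivial. A matrix element of $X_aZ_b$ between two such vectors is $P^{-1}\sum_x\chi(x+a)\bar\chi'(x)e(bx)$. This is a Jacobi sum if $b=0$, and is covered by Weil's bound (\ref{weil}) otherwise. Thus, for non-trivial $\chi,\chi'$ and $(a,b)\ne(0,0)$,
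\begin{equation}\label{eth}
 |\la\phi_\chi|X_aZ_b|\phi_{\chi'}\ra|\le CQ^{-1/2}.
\end{equation}
For the operators $Y_a$ the same bound also holds for the trivial character and for $|0\ra$.

Let $\Theta$ be complex conjugation followed by the Fourier transform $|x\ra\mapsto Q^{-1/2}\sum_ye(xy)|y\ra$. It is an antiunitary involution which exchanges $X_a$ with $Z_a$ and $U_s$ with $U_{1/s}$. It therefore commutes with every $\Pi_\chi$ and every $Y_a$, $a\in\mathcal N$. For non-trivial $\chi$, the phase of $\phi_\chi$ is now changed so that $\Theta\phi_\chi=\phi_\chi$. The matrix elements of $Y_a$ between these vectors are then real.

Let $\nu$ be the character with $\nu(\mm)=e^{2\pi i/P}$. Choose $\chi$ uniformly at random, independently of the $\alpha_a$. It marks the centre of the window. Write $\Pi_k=\Pi_{\chi\nu^k}$ for $|k|<P/2$, and
\begin{equation}
 F_{ij}^{ab}=Q\Tr(\Pi_iY_a\Pi_jY_b).
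\end{equation}
These numbers are bounded, by (\ref{eth}). The following lemma is proved in Appendix \ref{sums}.

\begin{lemma}\label{moments}
Uniformly in $a,b\in\mathcal N$ and in all indices,
\begin{align}
 \E\,F_{ij}^{ab}&=\delta_{ab}+O(Q^{-1}),\label{m1}\\
 \E\,F_{ij}^{ab}\overline{F_{kl}^{ab}}&=\mathbf 1\big[\{i,j\}=\{k,l\}\big]+O(Q^{-1/2})\qquad\text{if }a\ne b,\label{m2}\\
 Q^2\,\E\Tr\big(\Pi_lY_a\Pi_kY_b\Pi_{l'}Y_b\Pi_{k'}Y_a\big)&=\delta_{kk'}+\delta_{ab}\delta_{ll'}+O(Q^{-1/2}).\label{m3}
\end{align}
\end{lemma}

\subsection{Removal of the distant levels}
An eigenvalue of $U$ will be written as $\chi(\mm)e^{2\pi ix/P}$, and $x$ will be called a level. The levels of $U^0$ are the integers. Fix $\ell>0$ and consider $|x|\le\ell$; constants may now depend on $\ell$. Put
\begin{equation}
 M_0=\lceil K^{30}\rceil,\qquad M=M_0^{80},
\end{equation}
so that $M\le CL^{0.12}$. The aim is to compare the levels of $U$ with the eigenvalues of
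\begin{equation}
 H^M=\sum_{|k|\le M}k\,\Pi_k+V^M,\qquad V^M=\sum_{|k|,|l|\le M}\Pi_kV\Pi_l,
\end{equation}
acting on the range of $\sum_{|k|\le M}\Pi_k$. Ordinary perturbation theory does not suffice, because $\|V\|$ is exponentially large in these units.

Define
\begin{equation}
 \Lambda(x)=\sum_k\frac P\pi\tan\Big(\frac{\pi(k-x)}P\Big)\Pi_k,\qquad
 \widetilde V=\frac P\pi\tan\Big(\frac{\pi V}P\Big),\qquad T(x)=\Lambda(x)+\widetilde V .
\end{equation}
With high probability $\|V\|\le L^2\sqrt Q$, and so $\|\widetilde V-V\|\le CL^6Q^{-1/2}$. Write both $e^{2\pi iV/P}$ and $\bar\chi(\mm)e^{-2\pi ix/P}U^0$ as Cayley transforms. This shows that, for $x\notin\frac12+\mathbb Z$, the eigenvectors of $U$ with level $x$ are exactly
\begin{equation}\label{cayley}
 \big(1-i\pi\widetilde V/P\big)\zeta,\qquad T(x)\zeta=0 .
\end{equation}
At a half-integer, one block of $\Lambda$ has a pole. Such an $x$ is a level exactly when the compression of $T(x)$ to the other blocks is singular. Almost surely this never happens, since the relevant value of the characteristic polynomial of $U$ is analytic in $\alpha$ and non-zero at $\alpha=0$.

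Let $n_-$ denote the number of negative eigenvalues, and let $\Lambda_{>M}$ be the part of $\Lambda$ with $|k|>M$. Between poles $T(x)$ is strictly decreasing. Across a pole, $n_-(T)$ and $n_-(\Lambda_{>M})$ both fall by the rank of the singular block. So the number of levels in a subinterval of $[-\ell,\ell]$ is the increment of
\begin{equation}\label{count}
 n_-\big(T(x)\big)-n_-\big(\Lambda_{>M}(x)\big).
\end{equation}

Put $\la k\ra=1+|k|$ and $w=\sum_k\la k\ra^{2/5}\Pi_k$. Let $c=\sum_{|k|>M_0}c_k\Pi_k$ be the inverse of $\Lambda(x)$ on the blocks with $|k|>M_0$, so that $c_k=\frac\pi P\cot\frac{\pi(k-x)}P$. For $m\ge M_0$ define
\begin{equation}
 B_m=\sum_{|k|>\max(m,|l|)}\Pi_kV\Pi_l,\qquad D_m=\sum_{|k|=|l|>m}\Pi_kV\Pi_l,\qquad
 \Omega_m=cB_m,\qquad\Sigma_m=B_m^\dagger cB_m .
\end{equation}

\begin{lemma}\label{tails}
For $M_0\le m\le M$,
\begin{equation}
 \E\sup_{|x|\le\ell}\Big(\|w\,\Omega_mw^{-1}\|+\|w^{-1}(D_m-\Sigma_m)w^{-1}\|\Big)\le CK^2m^{-1/10}.
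\end{equation}
\end{lemma}
\begin{proof}
The numbers $c_k$, and also their derivatives in $x$, satisfy
\begin{equation}\label{ck}
 |c_k|\le C\la k\ra^{-1},\qquad|c_k+c_{-k}|\le C\la k\ra^{-2}.
\end{equation}
Both $\Omega_m$ and $\Sigma_m$ are linear in $c$, and a supremum over $x$ is at most the value at zero plus the integral of the norm of the derivative. It is therefore enough to prove the bound, without the supremum, for any real sequence obeying (\ref{ck}).

Write $w\,\Omega_mw^{-1}=KN^{-1/2}\sum_a\alpha_aA_a$, where
\begin{equation}
 A_a=\sqrt Q\sum_{k,l}s_{kl}\Pi_kY_a\Pi_l,\qquad
 s_{kl}=\la k\ra^{2/5}c_k\la l\ra^{-2/5}\,\mathbf 1\big[|k|>\max(m,|l|)\big].
\end{equation}
One has $\sum_ls_{kl}^2\le C/\la k\ra$ and $\sum_ks_{kl}^2\le C\la l\ra^{-4/5}\max(m,\la l\ra)^{-1/5}$. By (\ref{m3}) with $a=b$,
\begin{equation}
 \E\|A_a\|_4^4\le\sum_k\Big(\sum_ls_{kl}^2\Big)^2+\sum_l\Big(\sum_ks_{kl}^2\Big)^2+\frac C{\sqrt Q}\Big(\sum_{k,l}s_{kl}^2\Big)^2\le Cm^{-2/5}.
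\end{equation}
Wick's formula and H\"older's inequality give $\E\|\sum_a\alpha_aA_a\|_4^4\le3N\sum_a\E\|A_a\|_4^4$. Hence $\E\|w\,\Omega_mw^{-1}\|\le CKm^{-1/10}$.

Similarly $w^{-1}\Sigma_mw^{-1}=K^2N^{-1}\sum_{a,b}\alpha_a\alpha_bA_{ab}$, where
\begin{equation}
 A_{ab}=Q\sum_{l,l'}\big(\la l\ra\la l'\ra\big)^{-2/5}\sum_{|k|>\max(m,|l|,|l'|)}c_k\,\Pi_lY_a\Pi_kY_b\Pi_{l'} .
\end{equation}
By (\ref{m3}), with each sum over $k$ taken over the range just shown,
\begin{equation}
 \E\|A_{ab}\|_2^2\le\sum_{l,l'}\big(\la l\ra\la l'\ra\big)^{-4/5}\sum_kc_k^2+\sum_l\la l\ra^{-8/5}\Big(\sum_kc_k\Big)^2+CQ^{-1/10}\log^2Q .
\end{equation}
The first term is $O(m^{-3/5})$. The second is $O(m^{-2})$, by the cancellation between $k$ and $-k$ in (\ref{ck}). Wick's formula then gives
\begin{equation}
 \E\|w^{-1}\Sigma_mw^{-1}\|_2^2\le3K^4\max_{a,b}\E\|A_{ab}\|_2^2\le CK^4m^{-3/5}.
\end{equation}
Finally, (\ref{m1}) gives $\E\|w^{-1}D_mw^{-1}\|_2^2\le CK^2m^{-3/5}$.
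\end{proof}

\begin{lemma}\label{reduce}
With high probability the following both hold.
\begin{enumerate}
\item[(i)] Let $x_1<x_2$ be points of $[-\ell,\ell]$ that are not half-integers and are at distance at least $2/K$ from the spectrum of $H^M$. Then the number of levels of $U$ in $[x_1,x_2]$ equals the number of eigenvalues of $H^M$ there.
\item[(ii)] Every unit eigenvector of $U$ with level in $[-\ell,\ell]$ is within $1/L$ of the range of $\sum_{|k|\le L^3}\Pi_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the space into a core, with $|k|\le M_0$, and a far part, and use the subscripts $\rm c$ and $\rm f$ for the corresponding blocks. By Markov's inequality, with high probability the supremum in Lemma \ref{tails} is $o(1)$ for $m=M_0$, and is at most $\delta=K^3M_0^{-8}$ for $m=M$. By (\ref{m1}), also $\|V_{\rm cc}\|\le M_0^2$ with high probability. The rest of the argument is deterministic.

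Omit the subscript $m$ when $m=M_0$. Then $V=V_{\rm cc}+D+B+B^\dagger$ and $\Lambda\Omega=B$. Completing the square gives
\begin{equation}
 T=(1+\Omega)^\dagger\Lambda(1+\Omega)+R,\qquad R=V_{\rm cc}+D-\Sigma+(\widetilde V-V).
\end{equation}
So $T$ is congruent to
\begin{equation}
 T'=\Lambda+wR'w,\qquad R'=\big(1+w\Omega w^{-1}\big)^{-1\,\dagger}\,w^{-1}Rw^{-1}\,\big(1+w\Omega w^{-1}\big)^{-1}.
\end{equation}
The range of $\Omega$ lies in the far part, so $1+\Omega$ is block triangular and its core block is the identity. This has two consequences. First, $R'_{\rm ff}$ does not involve $V_{\rm cc}$, so that
\begin{equation}
 \|R'_{\rm ff}\|\le C,\qquad\|R'\|\le CM_0^2 .
\end{equation}
Secondly, $T$ and $T'$ have the same Schur complement onto the core.

Since $\|wcw\|\le CM_0^{-1/5}\to0$, the operator $\Lambda_{\rm ff}+t\,wR'_{\rm ff}w$ is invertible for $0\le t\le1$. It follows that $n_-(T_{\rm ff})=n_-(\Lambda_{\rm ff})$ and that $\|w(T'_{\rm ff})^{-1}w\|\le1$. The Schur complement is
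\begin{equation}\label{schur}
 \mathcal C=\Lambda_{\rm cc}+w\Big(R'_{\rm cc}-R'_{\rm cf}\,w(T'_{\rm ff})^{-1}w\,R'_{\rm fc}\Big)w,
\end{equation}
and $n_-(T)=n_-(\Lambda_{\rm ff})+n_-(\mathcal C)$.

Apply the same construction to $T^M=\Lambda+V^M$. This replaces $\Omega$, $D$ and $\Sigma$ by $\Omega-\Omega_M$, $D-D_M$ and $\Sigma-\Sigma_M$, and removes the term $\widetilde V-V$. The operator $R'$ changes by $O(M_0^2\delta)$. By (\ref{schur}) and the resolvent identity, the new Schur complement $\mathcal C^M$ satisfies
\begin{equation}
 \|\mathcal C-\mathcal C^M\|\le CM_0^7\delta=o(1/K).
\end{equation}
Now $T^M$ is the direct sum of $\Lambda_{>M}$ and $H^M-x+O(M^3/P^2)$. If $x$ is at distance at least $2/K$ from the spectrum of $H^M$, then $\|(\mathcal C^M)^{-1}\|\le\|(T^M)^{-1}\|\le K$. In that case $\mathcal C$ is invertible and $n_-(\mathcal C)=n_-(\mathcal C^M)$. Hence $n_-(T)=n_-(T^M)$, and (\ref{count}) is the number of eigenvalues of $H^M$ below $x$. This proves (i).

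For (ii), let $T(x)\zeta=0$ and put $\zeta'=(1+\Omega)\zeta$. Then $\zeta'_{\rm c}=\zeta_{\rm c}$ and
\begin{equation}
 w\zeta'_{\rm f}=-w(T'_{\rm ff})^{-1}w\,R'_{\rm fc}\,w\zeta_{\rm c}.
\end{equation}
So $\|w\zeta\|\le2\|w\zeta'\|\le CM_0^3\|\zeta\|$. The part of $\zeta$ with $|k|>L^3$ therefore has norm at most $CM_0^3L^{-6/5}\|\zeta\|=o(1/L)\|\zeta\|$. The factor in (\ref{cayley}) differs from the identity by $O(L^2Q^{-1/2})$, which completes the proof.
\end{proof}

\subsection{The Gaussian window}
Except for $O(M)$ values of $\chi$, the window $|k|\le M$ does not contain the trivial character. In the basis $\phi_{\chi\nu^k}$, the operator $V^M/K$ is then a real symmetric matrix $\Xi$ of size $d=2M+1$. Given $\chi$, it is a centred Gaussian matrix. Let $\Xi^0$ be the symmetric matrix of size $d$ with independent standard normal entries on and above the diagonal.

\begin{lemma}\label{coupling}
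Let $\chi$ and $\chi'$ be independent, and let $\Xi$ and $\Xi'$ be the two windows obtained from the same $\alpha$. They can be coupled to two independent copies of $\Xi^0$, independent of $(\chi,\chi')$, so that each differs from its copy by $o(1/K)$ in norm with high probability.
\end{lemma}
\begin{proof}
Put $\xi_{ij}^a=\sqrt Q\,\la\phi_{\chi\nu^i}|Y_a|\phi_{\chi\nu^j}\ra$, so that $F_{ij}^{ab}=\xi_{ij}^a\xi_{ij}^b$. Given $\chi$, the covariance of $\Xi_{ij}$ and $\Xi_{kl}$ is $\mathbf C_{ij,kl}=N^{-1}\sum_a\xi_{ij}^a\xi_{kl}^a$. The excluded values of $\chi$ affect the following averages by $O(M/Q)$. By (\ref{m2}) and the boundedness of $F$,
\begin{equation}
 \E\,\mathbf C_{ij,kl}^2=\frac1{N^2}\sum_{a,b}\E\,F_{ij}^{ab}F_{kl}^{ab}=\mathbf 1\big[\{i,j\}=\{k,l\}\big]+O(1/N).
\end{equation}
By (\ref{m1}), $\E\,\mathbf C_{ij,ij}=1+O(1/N)$. Again by (\ref{m1}), the covariance of $\Xi_{ij}$ and $\Xi'_{kl}$ has mean square
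\begin{equation}
 \frac1{N^2}\sum_{a,b}\E\,F_{ij}^{ab}\;\E\,F_{kl}^{ab}=O(1/N).
\end{equation}
The covariance matrix $\mathbf C$ of all the entries on and above the two diagonals thus satisfies $\E\|\mathbf C-1\|_2^2\le CM^4/N$. Realise these entries as $\mathbf C^{1/2}\gamma$, with $\gamma$ a standard normal vector. Then
\begin{equation}
 \E\big|\mathbf C^{1/2}\gamma-\gamma\big|^2=\E\|\mathbf C^{1/2}-1\|_2^2\le\E\|\mathbf C-1\|_2^2=o(K^{-2}).
\end{equation}
\end{proof}

We use the following form of the theorem of Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}. Let $A$ be a deterministic real symmetric matrix of size $d$, with polynomially bounded norm, and let $m_A(z)=\Tr(A-z)^{-1}$. Let $W$ be a GOE matrix whose off-diagonal entries have variance one. Suppose that $\Ima m_A(E+i\eta)$ lies between two positive constants for $|E|\le E_*$ and $\eta_*\le\eta\le10d$. Suppose also that, for some fixed $\sigma>0$,
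\begin{equation}\label{lsy}
 d^\sigma\le\eta_*,\qquad E_*\le d^{1-\sigma},\qquad d^\sigma\eta_*\le\lambda^2\le d^{-1-\sigma}E_*^2 .
\end{equation}
Let $\omega=\omega(z)$ be the solution of $\omega=z+\lambda^2m_A(\omega)$ in the upper half plane, and put $\rho=\pi^{-1}\Ima m_A(\omega(i0))$. Then the correlation functions of $\rho\,(A+\lambda W)$ near zero converge vaguely to those of $\mathrm{Sine}_1$.

\begin{lemma}\label{goe}
The eigenvalue process of $\mathrm{diag}(-M,\dots,M)+K\Xi^0$ converges in distribution to $\mathrm{Sine}_1$.
\end{lemma}
\begin{proof}
Let $D_0=\mathrm{diag}(-M,\dots,M)$ and $\lambda=K/\sqrt2$. The matrix has the law of $A+\lambda W$, where $A=D_0+\lambda W'$ and $W'$ is an independent GOE matrix with its diagonal deleted. Take $\eta_*=K^{3/2}$ and $E_*=M^{3/4}$. Since $d$ is comparable to $K^{2400}$, condition (\ref{lsy}) holds. It remains to estimate $m_A$.

Let $\widehat A$ be $A$ with the deleted diagonal restored. Each eigenvalue of $\widehat A$ is a $CK$-Lipschitz function of standard normal variables. Outside an event of probability $O(M^{-10})$, all the eigenvalues of $\widehat A$ and of $A$ are therefore within $O(K\log M)$ of the mean eigenvalues of $\widehat A$. For $\eta=\Ima z\ge\eta_*$, displacements of this size multiply $\Ima m(z)$ by $1+o(1)$. So it suffices to estimate $y=\Ima\bar m$, where $\bar m=\E\,m_{\widehat A}(z)$.

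Put $G=(\widehat A-z)^{-1}$, $z'=z+\lambda^2\bar m$ and $G_0=(D_0-z')^{-1}$. Gaussian integration by parts gives
\begin{equation}\label{loop}
 \bar m=\Tr G_0+\lambda^2\,\E\Tr G_0\Big[(\Tr G-\bar m)G+G^2\Big].
\end{equation}
Here
\begin{equation}
 \|G_0\|_2^2\le\frac C{\lambda^2y},\qquad\E\|G\|_2^2=\frac y\eta,\qquad\E\|G^2\|_2^2\le\frac y{\eta^3},\qquad
 \E|\Tr G-\bar m|^2\le\frac{C\lambda^2y}{\eta^3},
\end{equation}
the last by the Poincar\'e inequality. The final term of (\ref{loop}) is thus $O((1+\sqrt y)/K)$. As $\Ima\Tr G_0\le C$ and $|\Tr G_0|\le C\log M$, it follows that $y\le C$, that $|z'-z|\le CK^2\log M$ and that $y=\Ima\Tr G_0+o(1)$. Consequently, with high probability, $\Ima m_A$ lies between two positive constants in the required region, and
\begin{equation}\label{pi}
 \Ima m_A(E+i\eta)=\pi+o(1)\qquad\text{for }|E|\le E_*,\quad\eta_*\le\eta\le E_* .
\end{equation}

Lastly, the equation for $\omega$ gives $\lambda^2\Ima m_A(\omega)\le\Ima\omega$. By the Cauchy--Schwarz inequality this implies $|\omega(i0)|\le\lambda\sqrt d\le E_*$. Since $\Ima m_A(E+i\eta)/\eta$ decreases in $\eta$, it also implies, with (\ref{pi}), that $\Ima\omega(i0)\ge\eta_*$. Hence $\rho=1+o(1)$. The process $\mathrm{Sine}_1$ is determined by its correlation functions, so the lemma follows.
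\end{proof}

\subsection{Completion of the proof}
Let $\mathcal X_\chi$ be the configuration of levels of $U$ relative to the centre $\chi$. Take $\chi$ and $\chi'$ independent and uniform among the characters whose value at $\mm$ lies in the given arc. This conditions on an event of probability bounded away from zero, so Lemmas \ref{reduce} and \ref{coupling} still apply.

By Lemmas \ref{coupling} and \ref{goe}, the spectra of the two matrices $H^M$ converge jointly to independent copies of $\mathrm{Sine}_1$. In particular, any fixed point is at distance at least $2/K$ from them with high probability. By Lemma \ref{reduce}(i), $(\mathcal X_\chi,\mathcal X_{\chi'})$ has the same limit. So for a bounded continuous functional $\Phi$, the average of $\Phi(\mathcal X_\chi)$ over $\chi$ has mean tending to $\E\,\Phi(\mathrm{Sine}_1)$ and variance tending to zero. That is, the empirical law of the $\mathcal X_\chi$ tends to $\mathrm{Sine}_1$ in probability.

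Since $\|U-U^0\|\to0$, the average number of points of $\mathcal X_\chi$ in $[0,1)$ tends to one, which is its mean under $\mathrm{Sine}_1$. These numbers are therefore uniformly integrable with respect to the average over $\chi$. For a bounded continuous function $h$, the convergence then extends to the functional
\begin{equation}
 \Phi=\sum_{x_i\in[0,1)}h(x_{i+1}-x_i,\ \dots,\ x_{i+k}-x_{i+k-1}),
\end{equation}
which is almost surely continuous under $\mathrm{Sine}_1$ and has mean $\int h\,d\mu_k$. This proves (i).

For (ii), take the whole circle and $\ell=1$. Call $\chi$ bad if Lemma \ref{reduce}(ii) fails for it, or if the window $|k|\le L^3$ contains the trivial character. The proportion of bad centres tends to zero in probability. By uniform integrability, so does the proportion of eigenphases lying in the cells $[0,1)$ of bad centres.

Suppose that neither $\theta_i$ nor $-\theta_i$ lies in such a cell. Then $\varphi$ is within $O(1/L)$ of a unit vector $\varphi'$ that is a combination of at most $4L^3+2$ vectors $\phi_{\chi'}$ with $\chi'$ non-trivial. By (\ref{eth}), every non-identity product of Pauli matrices has expectation $O(L^3Q^{-1/2})$ in $\varphi'$. A Clifford unitary permutes these products up to signs, so the same is true in $\mathcal U\varphi'$. Let $\varrho$ be the reduction of $\mathcal U\varphi'$ to a set of $l\le L/2$ qubits. Expanding $\varrho$ in the Pauli basis, as in \cite{KLW}, gives
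\begin{equation}
 \Tr\varrho^2\le2^{-l}\Big(1+\frac{CL^64^l}Q\Big)\le CL^62^{-l}.
\end{equation}
The entropy of $\varrho$ is at least $-\log_2\Tr\varrho^2\ge l-6\log_2L-C$. By Fannes' inequality, passing from $\varphi'$ to $\varphi$ changes it by $O(1)$. Sets of more than $L/2$ qubits are covered by taking complements. This proves (ii). \qed

\section{Discussion and open questions}\label{dis}
\subsection{Generic couplings}
Theorem \ref{main} shows that a nearest-neighbour chain of fixed local dimension can have a Gaussian density of states, random matrix level statistics and nearly maximal eigenstate entanglement together. It does not show that a generic chain has them. The angles $\epsilon\alpha_j$ are of order $2^{-L/2}$, up to powers of $L$, and the proof uses the arithmetic of $U^0$. It would be of interest to remove the upper bound in (\ref{K}). The case of independent couplings of equal strength, studied numerically in \cite{KLW,KLW2}, remains open, as does the translationally invariant case.

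\subsection{The clock}
The clock spins are integrable, and their mode occupations are conserved. This accounts for the missing bit per site in Theorem \ref{main}(iii). It also makes the bands very narrow, so that the density of states is Gaussian on large scales but irregular on intermediate ones. For this reason Theorem \ref{main}(ii) is stated for ratios, which need no unfolding. A proof for a Hamiltonian whose bands overlap and mix would be a substantial further step.

\subsection{Other symmetry classes}
The orthogonal class appears because $\Theta$ commutes with the perturbation. Perturbations $X_aZ_b$ with varying $a/b$ should give the unitary class. The present method would then require the discrete logarithms of the ratios $a/b$ to be equidistributed, and we have not proved this for nearest-neighbour operators.

\appendix
\section{Character sums}\label{sums}
Lemma \ref{moments} will now be proved. All characters are characters of $\F^\times$, and terms in which a character is evaluated at zero are omitted. Two known bounds are used.

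The first is Weil's bound for mixed sums \cite{Weil,CM}. If $b\ne0$, then for all $a,z_1,z_2,z_3\in\F$ and all characters $\rho_1,\rho_2,\rho_3$,
\begin{equation}\label{weil}
 \Big|\sum_{z\ne0}\rho_1(z+z_1)\rho_2(z+z_2)\rho_3(z+z_3)\,e(a/z+bz)\Big|\le C\sqrt Q .
\end{equation}
The second is Katz's bound for hypergeometric sums \cite[Theorem 8.4.2]{Katz}, which rests on Deligne's work. Let $\G(\rho)=\sum_x\rho(x)e(x)$ be the Gauss sum. If $p\ne p'$ and the lists $\rho_1,\dots,\rho_p$ and $\rho_1',\dots,\rho'_{p'}$ have no character in common, then for $t\ne0$,
\begin{equation}\label{katz}
 \Big|\frac1P\sum_\rho\rho(t)\prod_{i=1}^p\G(\rho_i\rho)\prod_{j=1}^{p'}\overline{\G(\rho_j'\rho)}\Big|\le\max(p,p')\,Q^{(p+p'-1)/2}.
\end{equation}
For fixed $p\ne p'$ the same order of magnitude holds for arbitrary lists. Indeed, a common character contributes the factor $Q$ for all but one $\rho$, and can be cancelled.

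Recall that $\F$ has characteristic two, so that squaring is a bijection and $P$ is odd. Write
\begin{equation}
 [v]=v+\frac1v=\frac{(1+v)^2}v,\qquad Y_a(x)=U_xY_aU_x^{-1}=iX_{ax}Z_{a/x}.
\end{equation}
In each calculation the projections are expanded by (\ref{proj}). The average over $\chi$ then forces the product of the summation variables to equal one.

\subsubsection*{Proof of (\ref{m1})}
The trace of $Y_a(s)Y_b$ vanishes unless $as=b=a/s$, that is, unless $s=1$ and $a=b$. In that case it equals $Q$. Hence $\E\,F_{ij}^{ab}=\delta_{ab}Q^2/P^2$.

\subsubsection*{Proof of (\ref{m2})}
Since $a\ne b$, the trace of $U_sY_aU_tY_b$ vanishes when $st=1$. Otherwise the underlying permutation has the single fixed point $(stb+sa)/(1+st)$, and
\begin{equation}
 \Tr(U_sY_aU_tY_b)=-e\Big(\frac{st(a^2+b^2)+ab(s+t)}{1+st}\Big).
\end{equation}
Therefore $\E\,F_{ij}^{ab}\overline{F_{kl}^{ab}}=Q^2P^{-4}\mathcal S$, where
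\begin{equation}
 \mathcal S=\sum_{st=s't'\ne1}\bar\nu\big(s^it^js'^{-k}t'^{-l}\big)\,e\Big(\frac{ab(s+t+s'+t')}{1+st}\Big).
\end{equation}
The substitution $s=yuv$, $t=y/(uv)$, $s'=yu/v$, $t'=yv/u$ is a bijection, and it gives
\begin{equation}
 \mathcal S=\sum_{u,v}\sum_{y\ne1}\nu_1(u)\nu_2(v)\nu_3(y)\,e\Big(ab\,\frac{[u][v]}{[y]}\Big),
\end{equation}
with $\nu_1=\bar\nu^{\,i-j-k+l}$, $\nu_2=\bar\nu^{\,i-j+k-l}$ and $\nu_3=\bar\nu^{\,i+j-k-l}$. Let $\delta_q$ be one if $\nu_q$ is trivial, and zero otherwise. The terms with $u=1$ or $v=1$ contribute $P^2(\delta_1+\delta_2)\delta_3+O(P)$.

In the remaining terms insert $e(z)=P^{-1}\sum_\rho\G(\bar\rho)\rho(z)$, which holds for $z\ne0$. Their sum becomes
\begin{equation}\label{mellin}
 \frac1P\sum_\rho\rho(ab)\,\G(\bar\rho)\,\mathfrak j_1(\rho)\,\mathfrak j_2(\rho)\,\mathfrak j_3(\bar\rho),\qquad
 \mathfrak j_q(\rho)=\sum_{v\ne0,1}(\nu_q\bar\rho)(v)\,\rho^2(1+v).
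\end{equation}
The trivial character contributes $-P^2\delta_1\delta_2\delta_3+O(P)$. For non-trivial $\rho$, the Jacobi sum $\mathfrak j_q(\rho)$ has modulus at most $\sqrt Q$. In characteristic two, $\G(\rho^2)=\G(\rho)$ and $\G(\bar\rho)=\overline{\G(\rho)}$. So, for all but a bounded number of $\rho$,
\begin{equation}
 \mathfrak j_q(\rho)=\frac{\G(\nu_q\bar\rho)\,\G(\rho^2)}{\G(\nu_q\rho)}=\frac1Q\,\G(\rho)\,\overline{\G(\nu_q\rho)\,\G(\bar\nu_q\rho)} .
\end{equation}
Up to an error $O(Q)$, the non-trivial characters in (\ref{mellin}) therefore contribute
\begin{equation}
 \frac1{QP}\sum_\rho\rho(ab)\,\G(\nu_3\rho)\,\G(\bar\nu_3\rho)\prod_{q=1,2}\overline{\G(\nu_q\rho)\,\G(\bar\nu_q\rho)} .
\end{equation}
This is $O(Q^{3/2})$ by (\ref{katz}) with $p=2$ and $p'=4$. Altogether
\begin{equation}
 \mathcal S=P^2\big(\delta_1\delta_3+\delta_2\delta_3-\delta_1\delta_2\delta_3\big)+O(Q^{3/2}).
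\end{equation}
Now $\delta_1\delta_3=1$ exactly when $(i,j)=(k,l)$, and $\delta_2\delta_3=1$ exactly when $(i,j)=(l,k)$. This gives (\ref{m2}).

\subsubsection*{Proof of (\ref{m3})}
Moving the operators $U_s$ through the product shows that the left side of (\ref{m3}) is
\begin{equation}\label{four}
 \frac{Q^2}{P^4}\sum\bar\nu\big(x_1^{l-k}x_2^{k-l'}x_3^{l'-k'}x_4^{k'-l}\big)\Tr\big(Y_a(x_1)Y_b(x_2)Y_b(x_3)Y_a(x_4)\big).
\end{equation}
The sum is over $(x_1,\dots,x_4)\in(\F^\times)^4$ modulo a common scaling. The trace vanishes unless
\begin{equation}
 a(x_1+x_4)=b(x_2+x_3),\qquad a\Big(\frac1{x_1}+\frac1{x_4}\Big)=b\Big(\frac1{x_2}+\frac1{x_3}\Big).
\end{equation}
If $x_1=x_4$, then $x_2=x_3$ and the trace is $Q$. These terms contribute $QP\delta_{kk'}$ to the sum.

Otherwise $x_1x_4=x_2x_3$, and there is a unique scaling with $(x_1,x_2,x_3,x_4)=(u,v,1/v,1/u)$. Here $u,v\ne1$ and $a[u]=b[v]$. Commuting each $Z$ past the later factors $X$ shows that the trace is $Q\,e(a^2/u^2+b^2/v^2)=Q\,e(a/u+b/v)$. These terms contribute
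\begin{equation}\label{curve}
 Q\sum_{\substack{u,v\ne1\\ a[u]=b[v]}}\bar\nu\big(u^{2l-k-k'}v^{k+k'-2l'}\big)\,e\Big(\frac au+\frac bv\Big).
\end{equation}
Put $z=(1+v)/(1+u)$. The value $z=1$ occurs only if $a=b$ and $u=v$, and it contributes $Q\delta_{ab}(P\delta_{ll'}-1)$. For $z\ne1$ the constraint is solved by
\begin{equation}
 u=\frac{a(1+z)}{z(a+bz)},\qquad v=\frac{bz(1+z)}{a+bz},\qquad\text{and then}\qquad\frac au+\frac bv=\frac az+bz+a+b .
\end{equation}
All but a bounded number of values of $z$ give exactly one term, so by (\ref{weil}) the rest of (\ref{curve}) is $O(Q^{3/2})$. Substituting these contributions in (\ref{four}) proves (\ref{m3}). \qed

\end{document}
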